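\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\title{The Brownian map embeds in $\R^4$\\ with subpolynomial distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Brownian map $(S,D)$ almost surely admits an embedding
$f:S\to\R^4$ such that $|f(x)-f(y)|=D(x,y)^{1+o(1)}$, uniformly as
$D(x,y)\to0$. The dimension $4$ is the smallest possible. Likewise, a
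uniform plane quadrangulation with $N$ faces embeds in $\R^4$ with
distortion $N^{o(1)}$. Both results come from a deterministic theorem:
for $n\geq4$, a compact planar geodesic space has such an embedding in
$\R^n$ if and only if its quasi-Assouad dimension is at most $n$. Since
general position does not embed surfaces in $\R^4$, the proof uses
\emph{non-crossing partitions}, which the tree of geodesics towards a
point induces on the level sets of the distance to that point.
\end{abstract}

\tableofcontents

\section{Introduction}

The Brownian map $(S,D)$ is the random metric space that describes large
random plane maps. If $Q_N$ is a uniform rooted quadrangulation of the
sphere with $N$ faces, then $Q_N$, with its graph distance multiplied by
$(9/8N)^{1/4}$, converges in law to $(S,D)$ in the Gromov--Hausdorff
sense \cite{LG13,Mi13}. The limit is a geodesic space homeomorphic to the
$2$-sphere \cite{LGP}, and its Hausdorff dimension is $4$ \cite{LG07}. It
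is defined as an abstract metric space, and one would like to know how
faithfully it can be realized as a surface in Euclidean space.

The known results on this question are obstructions. Troscheit \cite{Tr}
proved that $S$ is not doubling, so that neither $D$ nor any of its
snowflakes $D^{1-\eps}$ admits a bi-Lipschitz embedding in any $\R^n$.
Miller, Ransford and Yip \cite{MRY} proved that a uniform triangulation
with $N$ vertices requires distortion at least $(\log N)^{1/4-o(1)}$, even
in Hilbert space. These results leave open the possibility of an
embedding that preserves all the scaling exponents of $S$. Let us call a
map $f$ from a compact metric space $(X,d_X)$ to $\R^n$ a
\emph{quasi-Lipschitz embedding} if, for every $\eps>0$, there is a finite
$C$ such that
\[
C^{-1}d_X(x,y)^{1+\eps}\leq|f(x)-f(y)|\leq C\,d_X(x,y)^{1-\eps},
\qquad x,y\in X.
\]
Such a map preserves the Hausdorff dimension of every subset. We
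determine the least dimension in which the Brownian map has one.

\begin{thm}\label{thm:bm}
Almost surely, the Brownian map admits a quasi-Lipschitz embedding in
$\R^4$, and admits none in $\R^3$.
\end{thm}

The general embedding theorems do not reach this dimension. Those of
Assouad \cite{As} and of Naor and Neiman \cite{NN} require a doubling
space. A recent theorem of Fukano \cite{Fu} applies to the larger class
of almost homogeneous spaces and loses only a logarithmic factor, which
is less than we allow. However, already for doubling spaces, the
dimension it provides is more than three times the dimension of the
space. Two difficulties are specific to $\R^4$. The first is that there
is no volume to spare, as the image must have dimension $4$. The second
is that a generic map from a surface to $\R^4$ has double points, and
these survive small perturbations.

Very little about the Brownian map enters the proof. For a metric space
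$X$, let $P_X(\rho,r)$ be the largest number of points at mutual
distances at least $r$ in a closed ball of radius $\rho$. Consider the
condition
\begin{equation}\label{eq:qa}
\forall\eps>0,\ \exists C<\infty:\quad
P_X(\rho,r)\leq C\,r^{-\eps}(\rho/r)^n
\quad\text{for all }0<r\leq\min(\rho,1).
\end{equation}
It says that the \emph{quasi-Assouad dimension} of $X$, introduced by
L\"u and Xi \cite{LX}, is at most $n$.

\begin{thm}\label{thm:main}
Let $n\geq4$, and let $X$ be a compact geodesic metric space homeomorphic
to a subset of the $2$-sphere. Then $X$ admits a quasi-Lipschitz
embedding in $\R^n$ if and only if \eqref{eq:qa} holds.
\end{thm}

The space need not be doubling, and no bound is assumed on the size of
the region that a short loop can cut off. The proof is quantitative, and
also applies to finite maps. The \emph{distortion} of an injection is the
product of its Lipschitz constant and that of its inverse.

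\begin{thm}\label{thm:quad}
For every $\eps>0$, with probability tending to $1$ as $N\to\infty$, the
vertex set of $Q_N$ embeds in $\R^4$ with distortion at most $N^\eps$,
while each of its embeddings in $\R^3$ has distortion at least
$N^{1/12-\eps}$.
\end{thm}

We describe the strategy for $n=4$. The first coordinate is the distance
to a root, for a slightly perturbed metric. The second is chosen so that
each fiber of the resulting map to $\R^2$ breaks, at every scale, into a
controlled number of small clusters. The geodesics to the root order the
points of a fiber, and planarity forces the clusters to form a
non-crossing partition for this order. The last two coordinates are
weighted ranks of the clusters, sorted respectively by their first and by
their last point. As the clusters grow, one of these two orders may
reverse for a given pair of points, but never both. This is what excludes
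double points.

Section \ref{sec:prelim} reduces Theorems \ref{thm:bm} and \ref{thm:main}
to two statements about finite plane graphs, Propositions \ref{prp:base}
and \ref{prp:lift}. The first is proved in Section \ref{sec:base}. The
second is proved in Section \ref{sec:lift}, using the partitions built in
Section \ref{sec:nc}. Theorem \ref{thm:quad} is proved in Section
\ref{sec:quad}.

\paragraph{Notation conventions.}
The integer $n\geq4$ is fixed, and $|\cdot|$ is the supremum norm. In
Sections \ref{sec:prelim} to \ref{sec:lift}, the constants implicit in
$O(\cdot)$ depend only on $n$. We write $\osc_W\varphi$ for the diameter
of $\varphi(W)$. A set of vertices of a graph is \emph{connected} if it
induces a connected subgraph; its diameter is always measured in the
whole graph. We use two numerical constants, $\Lambda=10^{15}$ and
$A=10\Lambda$.

\section{Preliminaries}\label{sec:prelim}

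\subsection{Scales and graphs}\label{sec:setting}

We work with scales $1=r_0>r_1>\dots>r_J$ and with numbers $2\leq
K_1\leq\dots\leq K_J$, such that
\begin{equation}\label{eq:scales}
R_j:=r_{j-1}/r_j\geq A^3,\qquad K_j\geq\log(1/r_j),\qquad 1\leq j\leq J.
\end{equation}
The loss at scale $r_j$ will be a bounded power of
\[
E_j=K_1K_2\cdots K_j\,\max_{i\leq j}R_i .
\]
Let $G$ be a finite connected plane graph with positive edge lengths,
viewed as a geodesic space whose edges are segments. We call its metric
$d_0$, and assume that
\begin{equation}\label{eq:pack}
\diam G\leq1,\qquad P_G(\rho,r)\leq K_j(\rho/r)^n
\quad\text{whenever }\rho\geq r\geq r_j .
\end{equation}
We subdivide $G$ so that it is simple and its edges have length at most
$r_J$. We let $V$ be its vertex set and fix a root $o\in V$. Closed balls
of $(V,d_0)$ are written $B_0(x,\rho)$.

For each $r$, fix a maximal set $\cN(r)\subset V$ of vertices at mutual
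$d_0$-distances at least $r$, and put $\cN_j=\cN(r_j)$. Every vertex is
within distance $r$ of $\cN(r)$, and \eqref{eq:pack} bounds the number of
points of $\cN(r)$ in a ball. Note that
\begin{equation}\label{eq:small}
\#\cN_j\leq e^{O(K_j)},\qquad j\leq K_j,\qquad A^j\leq E_j^{O(1)},
\end{equation}
and that constant factors can be absorbed in $K_j^{O(1)}$.

\subsection{Plan of the proof}

The embedding has the form $f=(g,h)$, with $g$ valued in $\R^{n-2}$ and
$h$ valued in $\R^2$. For $p=(p_1,p')\in\R\times\R^{n-3}$, define
\[
\|p\|_j=\frac1{r_j}\max\Big(|p_1|,\frac{|p'|}{2A^j}\Big).
\]
These norms satisfy
\begin{equation}\label{eq:norms}
r_j\|p\|_j\leq|p|\leq2A^jr_j\|p\|_j,\qquad \|p\|_{j+1}\geq4\|p\|_j .
\end{equation}

\begin{prp}\label{prp:base}
One can multiply the edge lengths of $G$ by factors in $[1/2,1]$, and
find $u:V\to\R^{n-3}$, so that the following holds. Let $d$ be the new
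metric, with closed balls $B(x,\rho)$, let $Z=d(o,\cdot)$ and let
$g=(Z,u)$. Then, for $1\leq j\leq J$:
\begin{itemize}
\item[\rm(G1)] $\|g(x)-g(y)\|_j\leq\max(1,d(x,y)/r_j)$ for all $x,y\in V$;
\item[\rm(G2)] if $W\subset V$ is connected and $g(W)$ has
$\|\cdot\|_j$-diameter at most $50$, then $W$ has $d$-diameter at most
$\Lambda r_j$;
\item[\rm(G3)] for all $x\in V$ and $p\in\R^{n-2}$,
\[
\#\{a\in\cN_j\cap B(x,\Lambda r_{j-1}):\|g(a)-p\|_j\leq5\}
\leq K_j^{O(1)}R_j^2 .
\]
\end{itemize}
\end{prp}

Thus the fibers of $g$ are disconnected at every scale, and have no more
points than a two-dimensional set. The second proposition says that they
can all be placed in the plane at once.

\begin{prp}\label{prp:lift}
With $g$ as in Proposition \ref{prp:base}, there is a map
$h:V\to[-2,2]^2$ such that $f=(g,h)$ satisfies, for all $x,y\in V$,
\begin{align}
d_0(x,y)\leq r_j\ &\Longrightarrow\ |f(x)-f(y)|\leq E_j^{O(1)}r_j,
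&&1\leq j\leq J,\label{eq:up}\\
d_0(x,y)\geq r_{j-1}\ &\Longrightarrow\ |f(x)-f(y)|\geq E_{j+1}^{-O(1)}r_j,
&&1\leq j<J.\label{eq:low}
\end{align}
\end{prp}

By (G1) with $j=1$, we also have $\diam f(V)\leq2A$. To pass from graphs
to $X$, we use a standard approximation.

\begin{lmm}\label{lmm:approx}
Let $X$ be a compact geodesic space with $\diam X\leq1$, and let
$\eta>0$. There is a finite connected graph $G$, embedded in $X$ and
$\eta$-dense in $X$, whose path metric satisfies $d_X\leq d_0\leq
d_X+\eta$.
\end{lmm}

\begin{proof}
Take a finite $\delta^2$-dense set $F$, with $\delta<1$, and join by a
geodesic any two points of $F$ at distance at most $3\delta$. We add
these geodesics one at a time, keeping their union a finite graph with
geodesic edges. To do so, follow the new geodesic until it first meets an
old edge, and replace its portion up to its last visit to that edge by
the corresponding part of the edge. Then continue with the remaining old
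edges. The length does not change, and finitely many new arcs are
created.

Let $x,y\in F$. Cut a geodesic between them into at most $1+1/\delta$
pieces of length at most $\delta$, and move the cut points to $F$. This
gives $d_0(x,y)\leq d_X(x,y)+4\delta$. Every point of $G$ is within
$d_0$-distance $3\delta$ of $F$, so it suffices to take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X$ has a quasi-Lipschitz embedding in $\R^n$, comparing volumes shows
that $P_X(\rho,r)$ is at most a constant times
$(\rho^{1-\eps}/r^{1+\eps})^n\leq r^{-2n\eps}(\rho/r)^n$, for $r\leq
\min(\rho,1)$. So \eqref{eq:qa} is necessary, and this holds for every
$n\geq1$.

Conversely, assume \eqref{eq:qa}, and rescale so that $\diam X\leq1/2$.
Let
\[
K(r)=\max\Big(2,\ \log\frac1r,\
\sup_{\rho\geq r'\geq r}(r'/\rho)^nP_X(\rho,r'/2)\Big),\qquad
\eps(\tau)=\sup_{\sigma\geq\tau}\frac{\log K(e^{-\sigma})}{\sigma}.
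\]
By \eqref{eq:qa}, $\eps(\tau)\to0$ as $\tau\to\infty$. Take $\tau_1$
large, and set
\[
\tau_{j+1}=\big(1+\sqrt{\eps(\tau_j)}\big)\tau_j,\qquad
r_j=e^{-\tau_j},\qquad K_j=K(r_j).
\]
Since $\tau_{j+1}-\tau_j\geq\sqrt{\tau_1\log2}$, the conditions
\eqref{eq:scales} hold and $r_j\to0$. Moreover
$\tau_{j+1}-\tau_j=o(\tau_j)$ and $\log K_{j+1}\leq
\eps(\tau_j)\tau_{j+1}=o(\tau_{j+1}-\tau_j)$. Therefore
\begin{equation}\label{eq:o1}
r_{j+1}=r_j^{1+o(1)},\qquad E_j=r_j^{-o(1)}.
\end{equation}

For each $J$, apply Lemma \ref{lmm:approx} with $\eta=r_J/2$. The graph
obtained is planar, and it satisfies \eqref{eq:pack} by the choice of
$K$. Compose the map of Proposition \ref{prp:lift} with a map sending
each point of $X$ to a nearest vertex. After a translation, this gives
$f_J:X\to[-2A,2A]^n$. By Tychonoff's theorem, the sequence $(f_J)$ has a
cluster point $f$ for pointwise convergence. For every $j$, this map
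satisfies the conclusion of \eqref{eq:up} when $d_X(x,y)<r_j$, and that
of \eqref{eq:low} when $d_X(x,y)>r_{j-1}$. By \eqref{eq:o1}, it is a
quasi-Lipschitz embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bm}]
The Brownian map carries a probability measure $\lambda$ with the
following property. Almost surely, for every $\eps\in(0,1)$, there are
$c,C\in(0,\infty)$ such that
\begin{equation}\label{eq:vol}
c\,r^{4+\eps}\leq\lambda(B_D(x,r))\leq C\,r^{4-\eps},
\qquad x\in S,\quad0<r\leq1 .
\end{equation}
The upper bound follows from \cite[Corollary 6.2]{LG10}. Both bounds are
stated in \cite[Section 3]{Mi13}, for two metrics which that paper proves
to be equal. Comparing the volumes of disjoint balls of radius $r/3$ with
that of a ball of radius $2\rho$, we get \eqref{eq:qa} with $n=4$. As $S$
is a geodesic space homeomorphic to the sphere, Theorem \ref{thm:main}
applies. The upper bound in \eqref{eq:vol} also gives $P_S(\diam
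S,r)\geq C^{-1}r^{-4+\eps}$, so \eqref{eq:qa} fails for $n=3$.
\end{proof}

\section{A projection with small fibers}\label{sec:base}

This section proves Proposition \ref{prp:base}. Property (G3) will come
from random perturbations at all dyadic scales, and (G2) from a
deterministic perturbation at each scale $r_j$.

\subsection{Level sets of the distance to the root}

We begin with a moment estimate. Random maps are used in a similar way to
spread out the points of a metric space in \cite{Fe,KL}. Given distinct
vertices $x_1,\dots,x_m$, we write
\[
\rho_i=\min_{l<i}d_0(x_l,x_i),\qquad2\leq i\leq m .
\]

\begin{lmm}\label{lmm:mom}
Let $1\leq b\leq q\leq n$, $M\geq1$ and $\rho\in[r_j,2]$. Let
$F\subset\cN_j$ lie in a $d_0$-ball of radius $\rho$, and assume that
$\#(F\cap B_0(x,t))\leq M(t/r_j)^q$ for all $x\in V$ and $t\geq r_j$. Let
$Y$ be a random subset of $F$ such that, for all distinct
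$x_1,\dots,x_m\in F$,
\begin{equation}\label{eq:joint}
\PP(x_1,\dots,x_m\in Y)\leq\prod_{i=2}^m(Mr_j/\rho_i)^b .
\end{equation}
Then for every integer $m\geq1$, outside an event of probability at most
$e^{-m}\#F$, we have $\#Y\leq m(MK_j)^{O(1)}(\rho/r_j)^{q-b}$.
\end{lmm}

\begin{proof}
Splitting $F$ into $O(K_j)$ dyadic annuli around $y\in F$ gives
\[
\sum_{x\in F\setminus\{y\}}\big(Mr_j/d_0(x,y)\big)^b\leq\Sigma,
\qquad\text{where }\Sigma=(MK_j)^{O(1)}(\rho/r_j)^{q-b}\geq1 .
\]
Sum \eqref{eq:joint} over $x_m$, then over $x_{m-1}$, and so on. The
expected number of $m$-tuples of distinct points of $Y$ is at most
$(m\Sigma)^m\#F$. If $\#Y\geq4m\Sigma$, there are at least
$(3m\Sigma)^m$ such tuples, and Markov's inequality concludes.
\end{proof}

We will apply this lemma with $M=K_j^{O(1)}$ to $e^{O(K_j)}$ random sets
for each $j$, taking for $m$ a large multiple of $\lceil K_j\rceil$. By
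\eqref{eq:small}, the probability of a failure at level $j$ is then at
most $e^{-2j}$. So with positive probability all these sets, for all $j$,
satisfy $\#Y\leq K_j^{O(1)}(\rho/r_j)^{q-b}$.

\begin{lmm}\label{lmm:Z}
One can multiply the edge lengths by factors in $[1/2,1]$ so that the new
distance $Z$ to the root satisfies
\[
\#\{a\in\cN_j\cap B_0(x,\rho):|Z(a)-z|\leq6r_j\}
\leq K_j^{O(1)}(\rho/r_j)^{n-1}
\]
for all $1\leq j\leq J$, $x\in V$, $\rho\geq r_j$ and $z\in\R$.
\end{lmm}

\begin{proof}
Consider the pairs $(k,a)$ with $r_J\leq2^{-k}\leq1$ and
$a\in\cN(2^{-k})$. Say that $(k,a)$ \emph{affects} the edges with an
endpoint in $B_0(a,2^{1-k})$. Let $m_k$ be the largest number of pairs
with first entry $k$ affecting one edge, and let
$\omega_k=1/(2(k+1)^2m_k)$. Then $\omega_k\geq K_j^{-O(1)}$ when
$2^{-k}\geq r_j$. With independent variables $\xi_{k,a}$, uniform in
$[0,1]$, we multiply the length of each edge $e$ by
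\[
\frac12\Big(1+\sum_{(k,a)\text{ affects }e}\omega_k\,\xi_{k,a}\Big)
\in[1/2,1].
\]

Let $F=\cN_j\cap B_0(x_0,\rho)$ and $Y=\{a\in F:Z(a)\in I\}$, where $I$
is an interval of length $r_j$. It is enough to bound $\#Y$ when
$x_0\in\cN_j$, $\rho\leq2$ is of the form $2^lr_j$, and $I$ meets $[0,1]$
and has endpoints in $r_j\Z$. There are $e^{O(K_j)}$ such choices. So the
result will follow from Lemma \ref{lmm:mom}, with $q=n$ and $b=1$, once
we check \eqref{eq:joint}.

Let $\cE_i$ be the event that $Z(x_1),\dots,Z(x_i)\in I$. For each
$i\geq2$ such that $\rho_i\geq64r_j$, choose a pair $(k,a)$ with
\begin{equation}\label{eq:choice}
\rho_i/64<2^{-k}\leq\rho_i/32,\qquad d_0(a,x_i)\leq2^{-k},
\end{equation}
and put $\xi_i=\xi_{k,a}$. Distinct indices get distinct pairs, because
$a$ is at distance at least $31\cdot2^{-k}$ from $x_1,\dots,x_{i-1}$.

On $\cE_i$, a shortest path from $o$ to $x_l$, with $l<i$, avoids the
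ball $B_0(x_i,\rho_i/8)$. Indeed, if it visited a vertex $y$ of this
ball, then
\[
Z(x_l)=Z(y)+d(y,x_l)\geq Z(x_i)-\frac{\rho_i}8+\frac{7\rho_i}{16}
>Z(x_i)+r_j .
\]
This has two consequences. First, these paths use no edge affected by
$(k,a)$, so $\cE_{i-1}$ still holds if we increase $\xi_i$ to $1$.
Second, $o\notin B_0(x_i,\rho_i/8)$ unless $\cE_i$ is empty. Every path
from $o$ to $x_i$ then has $d_0$-length at least $2^{-k}$ in edges
affected by $(k,a)$, so $Z(x_i)$ increases with $\xi_i$ at rate at least
$\omega_k2^{-k-1}$. Hence, conditionally on all variables but $\xi_i$,
the probability of $\cE_i$ is at most
\[
K_j^{O(1)}\frac{r_j}{\rho_i}\,
\mathbf 1\{\cE_{i-1}\text{ holds when $\xi_i$ is set to }1\}.
\]
This bound is valid for all values of the other variables, so we can
apply it successively for $i=m,m-1,\dots,2$. When $\rho_i<64r_j$ we
simply use $\cE_i\subset\cE_{i-1}$. This proves \eqref{eq:joint}.
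\end{proof}

From now on we fix these lengths. Unless $d_0$ is mentioned, distances,
diameters and Lipschitz constants refer to the new metric $d$. We also
fix a tree $T$ of shortest paths to $o$. Adding a neighbor to a connected
set increases its diameter by at most $r_J$. So a connected set of
diameter larger than $t>0$ contains a connected set with diameter in
$(t,t+r_J]$.

\subsection{Cutting the level sets}

The next lemma is a version of the chopping argument of Klein, Plotkin
and Rao \cite{KPR}; see also Fujiwara and Papasoglu \cite{FP}. Let
$z\in\R$, $s\geq100r_J$ and $H=\{x\in V:|Z(x)-z|\leq s\}$. Choose a base
vertex in each component of $H$. For $x\in H$, let $\psi(x)$ be the
length of a shortest path \emph{inside $H$} from $x$ to the base vertex
of its component.

\begin{lmm}\label{lmm:slab}
If $W\subset H$ is connected and $\osc_W\psi\leq\ell$, where $\ell\geq
s$, then $\diam W\leq100\ell$.
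\end{lmm}

\begin{proof}
Let $\psi_0=\min_W\psi$. If $z\leq s$, then $\diam H\leq4s$. If
$\psi_0\leq6s$, then $\diam W\leq14\ell$. Assume that neither holds and
that $\diam W>100\ell$. Being connected, $W$ contains vertices
$a_1,a_2,a_3$ at mutual distances larger than $40\ell$. Let $\gamma_i$ be
a shortest path in $H$ from $a_i$ to the base vertex. Consider the
following sets:
\begin{itemize}
\item $H_1$ consists of $W$ and the vertices of
$\gamma_1,\gamma_2,\gamma_3$ where $\psi\geq\psi_0$;
\item $H_2$ consists of the vertices with $\psi<\psi_0-6s$ in the
component of $H$ containing $W$;
\item $H_3=\{Z<z-s\}$.
\end{itemize}
They are nonempty, connected and disjoint. Pick $b_i\in\gamma_i$ with
$|\psi(b_i)-\psi_0+3s|\leq s/2$. The path of $T$ from $b_i$ to $o$ has
length at most $2s$ in $H$, so $\psi$ stays in $[\psi_0-6s,\psi_0)$ on
this part of the path. Let $M_i$ be the union of this part and of the
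vertices of $\gamma_i$ where $\psi\in[\psi_0-6s,\psi_0)$. Each $M_i$ is
connected, is disjoint from $H_1,H_2,H_3$, and is adjacent to all three.
The sets $M_i$ are disjoint, since $M_i\subset B(a_i,9\ell)$. We have
found a $K_{3,3}$ minor in a planar graph, a contradiction.
\end{proof}

We now combine the functions $\psi$ of overlapping slabs. Neighboring
slabs get very different wavelengths, which prevents cancellations.

\begin{lmm}\label{lmm:light}
For every $r\geq r_J$, there is a $1$-Lipschitz function
$v:V\to[0,\Lambda r]$ such that every connected set $W$ with
$\osc_WZ\leq1000r$ and $\osc_Wv\leq1000r$ has diameter at most $\Lambda
r$.
\end{lmm}

\begin{proof}
Put $s=10^7r$ and $M=10^5$. For $k\in\Z$, let $\psi_k$ be the function
$\psi$ of the slab centered at $ks$, with half-width $s$ if $k$ is even
and $Ms$ if $k$ is odd. Let
\[
\vartheta_k(t)=\operatorname{dist}(t,2s\Z)\quad(k\text{ even}),\qquad
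\vartheta_k(t)=\frac{10}M\operatorname{dist}(t,2Ms\Z)\quad(k\text{ odd}).
\]
The maximum of $\vartheta_k$ is $s$ for even $k$ and $10s$ for odd $k$.
Let $\zeta:\R\to[0,1]$ be $4$-Lipschitz, equal to $1$ on $[-3/4,3/4]$ and
to $0$ outside $(-1,1)$. Define
\[
\tilde v=\sum_{k\in\Z}\zeta(Z/s-k)\,\vartheta_k(\psi_k),\qquad
v=\tilde v/200 .
\]
Each term, extended by $0$, is $41$-Lipschitz along edges, and at most
three terms are nonzero at the endpoints of a given edge. So $v$ is
$1$-Lipschitz, and $0\leq v\leq s$.

Let $W$ be as in the statement, so that $\osc_WZ\leq10^{-4}s$ and
$\osc_W\tilde v\leq s/50$. There is a $k$ such that $\zeta(Z/s-k)=1$ on
$W$. Values of $\psi_k$ at adjacent vertices differ by at most $r$.
Hence, if $\vartheta_k(\psi_k)$ oscillates by less than half of
$\max\vartheta_k$ on a connected set, then $\psi_k$ oscillates there by
at most one period of $\vartheta_k$.

If $k$ is odd, the other terms add up to a function with values in
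$[0,s]$ on $W$. So $\osc_W\vartheta_k(\psi_k)\leq2s$, whence
$\osc_W\psi_k\leq2Ms$. Lemma \ref{lmm:slab} gives $\diam
W\leq200Ms\leq\Lambda r$.

If $k$ is even, we claim that $\diam W\leq200s$. Otherwise, take a
connected $W'\subset W$ with diameter in $(200s,201s]$. Shortest paths
between points of $W'$ stay in the wide slabs of indices $k\pm1$, so
$\osc_{W'}\psi_{k\pm1}\leq201s$. Each of the terms of index $k\pm1$
therefore oscillates on $W'$ by at most $2010s/M+4\cdot10^{-4}\cdot10s<
s/10$. It follows that $\osc_{W'}\vartheta_k(\psi_k)<s/2$, whence
$\osc_{W'}\psi_k\leq2s$. Lemma \ref{lmm:slab} gives $\diam W'\leq200s$, a
contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prp:base}}

Property (G2) is akin to the Lipschitz lightness of Cheeger and Kleiner
\cite{CK}, which David \cite{Da} obtained for maps on snowflakes of
spaces of finite Nagata dimension. Here we need in addition that the
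first coordinate be a distance function, and that (G3) hold.

Let $v_j$ be given by Lemma \ref{lmm:light} with $r=r_j$. With
independent vectors $\xi_{j,k,a}$, uniform in $[0,1]^{n-3}$, let
\[
\varphi_j(x)=K_j^{-C}\sum_{k:\,r_j\leq2^{-k}\leq r_{j-1}}\
\sum_{a\in\cN(2^{-k})}\xi_{j,k,a}\,\big(2^{1-k}-d_0(x,a)\big)_+ .
\]
At most $K_j^{O(1)}$ terms are nonzero at any vertex. So we can fix
$C=C(n)$ such that $\varphi_j$ is always $1$-Lipschitz, with values in
$[0,r_{j-1}]^{n-3}$. With $e_1$ the first basis vector of $\R^{n-3}$, set
\[
u=\sum_{j=1}^J\big(A^jv_j\,e_1+A^{j-2}\varphi_j\big).
\]

Fix $j$, and write $u=A^jv_je_1+u'+u''$, where $u''$ gathers the terms of
index $i>j$. Summing geometric series, with $R_i\geq A^3$ and
$\Lambda\leq A$, we find that $u'$ is $2A^{j-1}$-Lipschitz and that
\[
\osc_Vu''\leq\sum_{i>j}2A^{i-2}r_{i-1}\leq3A^{j-1}r_j .
\]
So $|u(x)-u(y)|\leq2A^j\max(d(x,y),r_j)$, and (G1) follows.

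If (G2) failed, it would fail for a connected set $W$ with diameter in
$(\Lambda r_j,2\Lambda r_j]$. On this set, $\osc_WZ\leq50r_j$ and
$\osc_Wu\leq100A^jr_j$, so that
\[
\osc_Wv_j\leq100r_j+\frac{4\Lambda r_j+3r_j}A\leq1000r_j .
\]
This contradicts Lemma \ref{lmm:light}.

Both properties hold for all values of the random vectors, and it remains
to show that (G3) holds with positive probability. A ball $B(x,\Lambda
r_{j-1})$ is covered by $K_j^{O(1)}$ balls $B_0(x_0,r_{j-1})$ with
$x_0\in\cN(r_{j-1})$. Rounding $p$ to the grid $r_j\Z^{n-2}$, we see that
it suffices to bound the size of the sets
\[
Y=\{a\in F:|u(a)-p'|\leq12A^jr_j\},
\]
where $(p_1,p')$ is a grid point and
\[
F=\{a\in\cN_j\cap B_0(x_0,r_{j-1}):|Z(a)-p_1|\leq6r_j\}.
\]
Since $|g|\leq1$ and $A^jr_j\leq1$, only $e^{O(K_j)}$ of these sets can
be nonempty.

We check \eqref{eq:joint}. If $\rho_i\geq64r_j$, choose $(k,a)$ as in
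\eqref{eq:choice}. The coefficient of $\xi_{j,k,a}$ in $u$ vanishes at
$x_1,\dots,x_{i-1}$, and is at least $A^{j-2}K_j^{-C}\rho_i/64$ at $x_i$.
Conditioning on all other vectors, we get
\[
\PP(x_1,\dots,x_i\in Y)\leq\big(K_j^{O(1)}r_j/\rho_i\big)^{n-3}\,
\PP(x_1,\dots,x_{i-1}\in Y),
\]
which is also trivially true if $\rho_i<64r_j$. By Lemma \ref{lmm:Z}, we
may now apply Lemma \ref{lmm:mom} with $q=n-1$, $b=n-3$ and
$\rho=r_{j-1}$. It gives $\#Y\leq K_j^{O(1)}R_j^2$ for all these sets,
with positive probability. \qed

\section{Non-crossing partitions of the fibers}\label{sec:nc}

\subsection{The order given by the geodesic tree}

We order $V$ by the time of first visit in the contour of the plane tree
$T$, started at $o$. A partition of $V$ is \emph{non-crossing} if there
are no $x_1<x_2<x_3<x_4$ with $x_1,x_3$ in one block and $x_2,x_4$ in
another. For $p\in\R^{n-2}$, let
\[
\cN_j(p)=\{a\in\cN_j:\|g(a)-p\|_j\leq5\}.
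\]

\begin{lmm}\label{lmm:nc}
For all $j$ and $p$, there is a non-crossing partition $\Pi$ of $V$, with
blocks of diameter at most $\Lambda r_j$, such that each ball $B(a,2r_j)$
with $a\in\cN_j(p)$ lies within one block.
\end{lmm}

\begin{proof}
Let $U$ be the union of these balls and let $z=p_1-7r_j$, so that $z\leq
Z\leq z+14r_j$ on $U$. Let $W$ consist of $U$ and of all ancestors $y$,
in $T$, of points of $U$ such that $Z(y)\geq z$. The blocks of $\Pi$ are
the components of $W$ and the singletons outside $W$. Balls are
connected, so each of our balls lies within one block. Every $y\in W$ is
within distance $16r_j$ of $\cN_j(p)$, so $\|g(y)-p\|_j\leq21$ by (G1).
The diameter bound now follows from (G2).

If $z\leq0$, then $W$ has at most one component and $\Pi$ is
non-crossing. Otherwise, $T_0=\{Z<z\}$ is a subtree of $T$ that contains
$o$ and avoids $W$. For $x\in W$, let $x^*$ be the last vertex outside
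$T_0$ on the path of $T$ from $x$ to $o$. It lies in the same component
of $W$ as $x$. Suppose that $x_1<x_2<x_3<x_4$, with $x_1,x_3$ in a
component $W_1$ and $x_2,x_4$ in another component $W_2$. The subtrees
above distinct starred vertices are disjoint intervals for our order, and
$x_i^*\neq x_{i+1}^*$. Hence $x_1^*<x_2^*<x_3^*<x_4^*$, and the four
edges joining these vertices to their parents leave $T_0$ in this cyclic
order. Contract $T_0$ to a point. The first and third edges, together
with a path in $W_1$, form a Jordan curve that separates $x_2^*$ from
$x_4^*$ and avoids $W_2$. This contradicts the connectedness of $W_2$.
\end{proof}

A common refinement of non-crossing partitions, obtained by intersecting
their blocks, is non-crossing. So for $\cA\subset\cN_j$ there is a finest
non-crossing partition $\pi_j[\cA]$ of $V$ in which each ball
$B(a,2r_j)$, $a\in\cA$, lies within one block.

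If $\cA\subset\cN_j(p)$, then $\pi_j[\cA]$ refines the partition $\Pi$ of
Lemma \ref{lmm:nc}. A refinement of $\Pi$ is non-crossing exactly when
its restriction to each block of $\Pi$ is. Thus $\pi_j[\cA]$ can be
computed separately in each block of $\Pi$, and we obtain the following
locality property.
\begin{itemize}
\item[(L)] If $\cA\subset\cN_j(p)$, the blocks of $\pi_j[\cA]$ have
diameter at most $\Lambda r_j$. If $\cA'\subset\cN_j(p)$ agrees with
$\cA$ on $B(x,\Lambda r_j)$, then $x$ has the same block in $\pi_j[\cA]$
and in $\pi_j[\cA']$.
\end{itemize}

\subsection{A chain of partitions}

We want the partitions to change in only a few places at a time as $p$
moves. To achieve this, each net point gets its own threshold.

\begin{lmm}\label{lmm:gen}
For each $j$, there are $\theta_j\in(0,1/3]$, with
$1/\theta_j\leq E_j^{O(1)}$, and numbers $\delta_{j,a}\in[0,1]$ for
$a\in\cN_j$, with the following property. Let
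\[
\sigma_{j,a}(p)=\frac{\|g(a)-p\|_j-2-\delta_{j,a}}{\theta_j}.
\]
Then for every $p$, each ball of radius $2\Lambda r_{j-1}$ contains at
most $K_j^{O(1)}$ points $a\in\cN_j$ with $|\sigma_{j,a}(p)|\leq2$.
\end{lmm}

\begin{proof}
Let $1/\theta_j$ be three times the largest number of points of $\cN_j$
in a ball of radius $3\Lambda r_{j-1}$. Take the $\delta_{j,a}$
independent and uniform. For a fixed $p$ and a fixed such ball, the
number of points $a$ with $|\sigma_{j,a}(p)|\leq3$ is a sum of
independent Bernoulli variables, with mean at most $2$. It is at least
$m$ with probability at most $2^m/m!$. It suffices to consider balls
centered in $\cN_j$, and points $p$ in a $\theta_j$-net, for
$\|\cdot\|_j$, of the $4$-neighborhood of $g(\cN_j)$. These are
$e^{O(K_j)}$ choices, so a union bound with $m=O(K_j)$ concludes.
\end{proof}

For $p\in\R^{n-2}$ and $t\in[0,1]$, define the set of \emph{active}
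points and its partition by
\[
\cA_j(p,t)=\{a\in\cN_j:\sigma_{j,a}(p)\leq t\},\qquad
\pi_j(p,t)=\pi_j[\cA_j(p,t)].
\]
We also let $\pi_0(p,t)=\{V\}$. An active point satisfies
$\|g(a)-p\|_j\leq4$, so (L) applies. A point with $\|g(a)-p\|_j\leq2$ is
active for every $t$.

For $x\in V$, choose an \emph{anchor} $a_j(x)\in\cN_j$ within distance
$r_j$ of $x$. For $a\in\cN_j$, let
\[
\mu_{j,a}(p)=\min\{|\sigma_{j,b}(p)|:b\in\cN_j\cap B(a,\Lambda r_j)\},
\]
and say that $a$ is \emph{calm} at $p$ if $\mu_{j,a}(p)>1$.

\begin{lmm}\label{lmm:chain}
The following hold for every $p$.
\begin{itemize}
\item[\rm(i)] If $\|g(x)-p\|_j\leq1$, then for every $t$ the anchor
$a_j(x)$ is active, and its block in $\pi_j(p,t)$ contains $B(x,r_j)$.
\item[\rm(ii)] The partition $\pi_j(p,t)$ gets coarser as $t$ increases,
and $\pi_j(p,1)$ refines $\pi_{j-1}(p,0)$.
\item[\rm(iii)] If $a\in\cN_j$ is calm, then neither its block in
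$\pi_j(p,t)$ nor its being active depends on $t$.
\item[\rm(iv)] A ball of radius $\Lambda r_{j-1}$ contains at most
$K_j^{O(1)}$ points $a\in\cN_j$ with $\mu_{j,a}(p)\leq2$.
\end{itemize}
\end{lmm}

\begin{proof}
In (i), we have $\|g(a_j(x))-p\|_j\leq2$ by (G1), and $B(x,r_j)\subset
B(a_j(x),2r_j)$. The first part of (ii) is clear. For the second, let
$j\geq2$ and $a\in\cA_j(p,1)$. Then $\|g(a)-p\|_{j-1}\leq1$ by
\eqref{eq:norms}, so by (i) the ball $B(a,2r_j)$ lies within a block of
the non-crossing partition $\pi_{j-1}(p,0)$. Point (iii) follows from
(L), since no point of $B(a,\Lambda r_j)$ changes status as $t$ varies.
Point (iv) follows from Lemma \ref{lmm:gen}, since a ball of radius
$\Lambda r_j$ contains at most $K_j^{O(1)}$ points of $\cN_j$.
\end{proof}

\section{Separating the fibers}\label{sec:lift}

We now prove Proposition \ref{prp:lift}. It is known that every stable
smooth map from a closed surface to the plane lifts to an embedding in
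$\R^4$ (Yamamoto \cite{Ya}). We need a lift with bounds at every scale,
and we give it by explicit formulas.

\subsection{The last two coordinates}

Let $\kappa_j=K_j^c$, where $c=c(n)\geq1$ will be fixed in Lemma
\ref{lmm:bound}. Define amplitudes by
\[
\alpha_1=1,\qquad \alpha_{j+1}=\frac{\alpha_j}{1000\,\kappa_j^2R_j},
\qquad1\leq j\leq J .
\]
Once $c$ is fixed, they satisfy
\begin{equation}\label{eq:alpha}
E_j^{-O(1)}r_j\leq\alpha_{j+1}\leq r_j,\qquad
\frac{\alpha_j}{\kappa_jR_j}=1000\,\kappa_j\alpha_{j+1}.
\end{equation}
Let $\chi(t)=\min(1,(2-t)_+)$, which equals $1$ for $t\leq1$ and $0$ for
$t\geq2$.

Let $x\in V$, $p\in\R^{n-2}$, $q\in\R$ and $s,t\in[0,1]$. In the formulas
below, $[y]$ is the block of $y$ in $\pi_j(p,t)$. We call the block of
$x$ in $\pi_{j-1}(p,s)$ its \emph{parent block}, and the sums over $a$
run over the points of $\cA_j(p,t)$ in the parent block of $x$. We first
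rank the blocks by their first vertex:
\begin{align*}
w^-_{j,a}(p)&=R_j^{-2}+\chi(\mu_{j,a}(p)),\\
F_j^-(x,p;s,t)&=\frac1{\kappa_j}\sum_aw^-_{j,a}(p)\,
\sgn\big(\min[x]-\min[a]\big),\\
S_j^-(x,p)&=\sum_{i=1}^j\alpha_i\int_0^1\!\!\int_0^1
F_i^-(x,p;s,t)\,ds\,dt .
\end{align*}
Here $V$ is identified with an interval of integers, and $\sgn0=0$. The
few points that are not calm receive a large weight. We then rank the
blocks by their last vertex, counting only those on which $S_j^-$ is
close to $q$:
\begin{align*}
w^+_{j,a}(p,q)&=\chi\Big(\frac{|q-S_j^-(a,p)|}{3\alpha_{j+1}}\Big),\\
F_j^+(x,p,q;s,t)&=\frac1{\kappa_jR_j}\sum_aw^+_{j,a}(p,q)\,
\sgn\big(\max[x]-\max[a]\big),\\
S_j^+(x,p,q)&=\sum_{i=1}^j\alpha_i\int_0^1\!\!\int_0^1
F_i^+(x,p,q;s,t)\,ds\,dt .
\end{align*}
Finally, $h=(h^-,h^+)$ is given by
\[
h^-(x)=S_J^-(x,g(x)),\qquad h^+(x)=S_J^+\big(x,g(x),h^-(x)\big).
\]

We record two facts, for fixed values of $p,q,s,t$.
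\begin{itemize}
\item[(E)] If $x,y$ have the same block in $\pi_j(p,t)$, then
$F_j^\pm(x)=F_j^\pm(y)$. If they have the same block in $\pi_j(p,0)$,
then $S_j^\pm(x)=S_j^\pm(y)$.
\item[(M)] Suppose that $x,y$ have the same parent block, and let $a$ be
an active point of $[x]\cup[y]$. Then
\begin{align*}
\min[x]<\min[y]\ &\Longrightarrow\
F_j^-(y)-F_j^-(x)\geq w^-_{j,a}/\kappa_j,\\
\max[x]<\max[y]\ &\Longrightarrow\
F_j^+(y)-F_j^+(x)\geq w^+_{j,a}/(\kappa_jR_j).
\end{align*}
\end{itemize}
Fact (E) follows from Lemma \ref{lmm:chain}(ii). For (M), the sums for
$x$ and $y$ have the same range and the same weights. No sign decreases
when $x$ is replaced by $y$, and the sign of index $a$ increases by $1$.

\begin{lmm}\label{lmm:bound}
If $c$ is large enough, then $|F_j^-|\leq1$ and $|F_j^+|\leq1$ for all
$j$ and all values of the arguments.
\end{lmm}

\begin{proof}
In this proof, the implicit constants do not depend on $c$. The parent
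block $P$ of $x$ is contained in $B(x,\Lambda r_{j-1})$. By (G3) and
Lemma \ref{lmm:chain}(iv), the weights $w^-_{j,a}$ of its active points
add up to at most $K_j^{O(1)}$.

It remains to show that at most $K_j^{O(1)}R_j$ active points of $P$ have
$w^+_{j,a}>0$. By Lemma \ref{lmm:chain}(iv), we need only count the calm
ones. Each of them lies in a block $P'\subset P$ of $\pi_{j-1}(p,0)$. If
$j\geq2$, this block contains a point of $\cN_{j-1}$, by \eqref{eq:norms}
and Lemma \ref{lmm:chain}(i). So in all cases at most $K_j^{O(1)}$ blocks
$P'$ occur.

Fix one of them, and let $a,a'\in P'$ be calm and active, with
$\min[a]<\min[a']$. By Lemma \ref{lmm:chain}(iii), this is then true for
every $t$. The terms of index $i<j$ are the same for $a$ and $a'$ by (E),
so (M) gives
\[
S_j^-(a',p)-S_j^-(a,p)\geq\frac{\alpha_j}{\kappa_jR_j^2}.
\]
On points with $w^+_{j,a}>0$, the function $S_j^-(\cdot,p)$ takes values
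in an interval of length $12\alpha_{j+1}$. The points to be counted in
$P'$ thus belong to at most $1+12\alpha_{j+1}\kappa_jR_j^2/\alpha_j\leq
2R_j$ blocks of $\pi_j(p,t)$. By (L), each of these contains at most
$K_j^{O(1)}$ points of $\cN_j$.
\end{proof}

We fix such a $c$. Then $|h|\leq2$, and for all values of the arguments,
\begin{equation}\label{eq:tail}
|S_J^\pm-S_j^\pm|\leq2\alpha_{j+1}.
\end{equation}

\subsection{The upper bound}

\begin{lmm}\label{lmm:lip}
For every $x\in V$, the functions $p\mapsto S_j^-(x,p)$ and
$(p,q)\mapsto S_j^+(x,p,q)$ are $E_j^{O(1)}$-Lipschitz.
\end{lmm}

\begin{proof}
As $j\leq K_j$, it is enough to treat the term of index $j$, and to
compare points $p,\tilde p$ with $|p-\tilde p|\leq r_j$. For
$i\in\{j-1,j\}$, $i\geq1$, both $\cA_i(p,t)$ and $\cA_i(\tilde p,t)$ are
then contained in $\cN_i(p)$. A given point belongs to exactly one of
them for a set of values of $t$ of measure at most $|p-\tilde
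p|/(\theta_ir_i)$. The ball $B(x,2\Lambda r_{j-1})$ contains at most
$E_j^{O(1)}$ net points of these levels. Hence, outside a set of pairs
$(s,t)$ of measure at most $E_j^{O(1)}|p-\tilde p|/r_j$, the active
points of both levels in this ball are the same for $p$ and $\tilde p$.

On the exceptional set we use Lemma \ref{lmm:bound}. Outside it, (L)
shows that the parent block of $x$, and the blocks $[y]$ of its vertices,
are the same for $p$ and $\tilde p$. Only the weights change in
$F_j^\pm$, and there are at most $E_j^{O(1)}$ of them.

The weights $w^-_{j,a}$ are $1/(\theta_jr_j)$-Lipschitz. As
$\alpha_j\leq R_jr_j$, this proves the claim for $S_j^-$. It follows that
the weights $w^+_{j,a}$ are $E_j^{O(1)}/\alpha_{j+1}$-Lipschitz in
$(p,q)$. As $\alpha_j/\alpha_{j+1}\leq E_j^{O(1)}$, this proves the claim
for $S_j^+$.
\end{proof}

Let $d_0(x,y)\leq r_j$. Then $d(x,y)\leq r_j$, so $|g(x)-g(y)|\leq
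2A^jr_j\leq E_j^{O(1)}r_j$ by (G1). By Lemma \ref{lmm:chain}(i), $x$ and
$y$ have the same block in $\pi_j(g(x),0)$. So
$S_j^-(x,g(x))=S_j^-(y,g(x))$ by (E). Lemma \ref{lmm:lip} and
\eqref{eq:tail} now give
\[
|h^-(x)-h^-(y)|\leq E_j^{O(1)}|g(x)-g(y)|+4\alpha_{j+1}
\leq E_j^{O(1)}r_j .
\]
The same argument, with $(g,h^-)$ in place of $g$, bounds
$|h^+(x)-h^+(y)|$. This proves \eqref{eq:up}.

\subsection{The lower bound}

Let $1\leq k<J$, and let $x<y$ satisfy $d_0(x,y)\geq r_{k-1}$. Let $L\leq
E_{k+1}^{O(1)}$ bound the Lipschitz constants in Lemma \ref{lmm:lip} for
all indices up to $k+1$. By \eqref{eq:alpha}, the bound \eqref{eq:low}
for the index $k$ will follow if we derive a contradiction from
\begin{equation}\label{eq:absurd}
|f(x)-f(y)|\leq\frac{\alpha_{k+2}}{1+L}.
\end{equation}

\paragraph{Reduction to one fiber.}
Put $p=g(x)$ and $q=h^-(x)$. From now on, all partitions, weights and
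sums are taken at $(p,q)$, for $y$ as well as for $x$. By \eqref{eq:tail}
and \eqref{eq:absurd}, for $i\leq k+1$,
\begin{equation}\label{eq:close}
|h^\pm(x)-S_i^\pm(x)|\leq2\alpha_{i+1},\qquad
|h^\pm(x)-S_i^\pm(y)|\leq3\alpha_{i+1}.
\end{equation}
Also $\|g(y)-p\|_i\leq1$, because $\alpha_{k+2}\leq r_{k+1}$. By Lemma
\ref{lmm:chain}(i), the anchors $a_i(x)$ and $a_i(y)$ are always active,
and lie in the blocks of $x$ and $y$ respectively. By (E) and
\eqref{eq:close}, both have weight $w^+=1$. We say that level $i$ is
\emph{calm} if both anchors are calm. If it is not, one of them has
weight $w^-\geq1$.

\paragraph{The first separating level.}
Since $d(x,y)\geq r_{k-1}/2>\Lambda r_k$, the partition $\pi_k(p,0)$
separates $x$ from $y$. Let $j\in\{1,\dots,k\}$ be the least index such
that $\pi_j(p,0)$ separates them. Let $I\subset[0,1]$ be the set of $t$
such that $\pi_j(p,t)$ separates them, and let $\beta$ be its measure.
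The active set is constant for small $t\geq0$, so $\beta>0$. Every
partition $\pi_{j+1}(p,t)$ separates $x$ from $y$.

Let $\Delta^\pm=S_{j+1}^\pm(y)-S_{j+1}^\pm(x)$. By \eqref{eq:close},
\begin{equation}\label{eq:delta}
|\Delta^-|\leq5\alpha_{j+2},\qquad|\Delta^+|\leq5\alpha_{j+2}.
\end{equation}
By (E), the terms of index $i<j$ cancel in $\Delta^\pm$, and so does the
part $t\notin I$ of the term of index $j$. Therefore
\begin{equation}\label{eq:dec}
\Delta^\pm=\beta\alpha_j\,b_1^\pm+(1-\beta)\alpha_{j+1}\,b_2^\pm
+\beta\alpha_{j+1}\,b_3^\pm .
\end{equation}
Here $b_1^\pm$ is the average of $F_j^\pm(y)-F_j^\pm(x)$ over the pairs
$(s,t)$ with $t\in I$. The numbers $b_2^\pm$ and $b_3^\pm$ are the
averages of $F_{j+1}^\pm(y)-F_{j+1}^\pm(x)$ over $s\notin I$ and over
$s\in I$, respectively. All of them lie in $[-2,2]$. If $\beta=1$, the
middle term is absent and statements about $b_2^\pm$ are to be ignored.

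In the averages $b_1^\pm$ and $b_2^\pm$, the vertices $x$ and $y$ have
the same parent block, so (M) applies. At a calm level, the blocks $[x]$
and $[y]$ do not depend on $t$, and neither does the order of their last
vertices. Hence
\begin{align}
\text{level $j$ is calm}\ &\Longrightarrow\
\beta=1\ \text{ and }\ |b_1^+|\geq\frac1{\kappa_jR_j},\label{eq:calm1}\\
\text{level $j+1$ is calm}\ &\Longrightarrow\
|b_2^+|\geq\frac1{\kappa_{j+1}R_{j+1}}.\label{eq:calm2}
\end{align}

\paragraph{One of the two orders never reverses.}
Let $M_x$ and $M_y$ be the blocks of $x$ and $y$ in the coarsest of the
partitions $\pi_j(p,t)$, $t\in I$. All the blocks $[x]$ and $[y]$ that
occur in $b_1^\pm$ and $b_2^\pm$ are contained in $M_x$ and $M_y$
respectively. Since this partition is non-crossing, we cannot have $\min
M_y<x<y<\max M_x$. This leaves two cases.

\medskip\noindent\emph{Case 1: $\max M_x<y$.}
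Then $\max[x]<\max[y]$ for all these blocks. By (M), $b_1^+\geq
1/(\kappa_jR_j)$ and $b_2^+\geq1/(\kappa_{j+1}R_{j+1})$. From
\eqref{eq:dec} and \eqref{eq:alpha},
\[
\Delta^+\geq\beta(1000\kappa_j-2)\alpha_{j+1}
+(1-\beta)\,1000\kappa_{j+1}\alpha_{j+2}>5\alpha_{j+2},
\]
which contradicts \eqref{eq:delta}.

\medskip\noindent\emph{Case 2: $x<\min M_y$.}
Then $\min[x]<\min[y]$ for all these blocks. If level $j$ were calm,
\eqref{eq:calm1} would give $|\Delta^+|\geq(1000\kappa_j-2)\alpha_{j+1}$,
contradicting \eqref{eq:delta}. So it is not calm, and (M) gives
$b_1^-\geq1/\kappa_j$ and $b_2^-\geq0$. Consequently
\[
5\alpha_{j+2}\geq\Delta^-\geq\frac{\beta\alpha_j}{2\kappa_j}
+(1-\beta)\alpha_{j+1}b_2^- .
\]
Both terms on the right are nonnegative. From the first we get
$\beta\alpha_j\leq10\kappa_j\alpha_{j+2}$, and in particular
$\beta\leq1/2$. From the second we then get
$b_2^-\leq10\alpha_{j+2}/\alpha_{j+1}<1/\kappa_{j+1}$. By (M), this
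forces level $j+1$ to be calm. Now \eqref{eq:dec}, \eqref{eq:calm2} and
\eqref{eq:alpha} yield
\[
|\Delta^+|\geq500\kappa_{j+1}\alpha_{j+2}-4\beta\alpha_j
\geq460\kappa_{j+1}\alpha_{j+2},
\]
which again contradicts \eqref{eq:delta}.

\medskip
So \eqref{eq:absurd} is impossible. This completes the proof of
Proposition \ref{prp:lift}, and with it those of Theorems \ref{thm:bm}
and \ref{thm:main}. \qed

\section{Back to random quadrangulations}\label{sec:quad}

We view $Q_N$ as a geodesic space whose edges have length $1$. In this
section, the constants $c,C>0$ may depend on $\delta$.

\begin{lmm}\label{lmm:quad}
For every $\delta\in(0,1)$, with probability tending to $1$, one has
$P_{Q_N}(\rho,r)\leq CN^{10\delta}(\rho/r)^4$ for all $\rho\geq r>0$.
\end{lmm}

\begin{proof}
Let $v_*$ be uniform among the $N+2$ vertices. We use the
Cori--Vauquelin--Schaeffer bijection; see \cite{CS,LGM} for the following
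facts. It encodes $(Q_N,v_*)$ by a uniform plane tree with $N$ edges,
whose vertices are those of $Q_N$ other than $v_*$. The root has label
$0$, and the label increments along edges are independent and uniform in
$\{-1,0,1\}$. Let $c_i$ be the vertex visited at time $i\in\{0,\dots,2N\}$
of the contour, and let $L_i$ be its label. Each corner of the tree emits
one edge of $Q_N$, and all edges arise in this way. Moreover,
\begin{gather*}
d_{Q_N}(v_*,c_i)=L_i-\min L+1,\\
d_{Q_N}(c_i,c_{i'})\leq L_i+L_{i'}-2\min_{[i,i']}L+2,\qquad i\leq i',
\end{gather*}
and $\EE|L_i-L_{i'}|^{4b}\leq C_b|i-i'|^b$ for every integer $b\geq1$.

We claim that, outside an event of probability $O(N^{-2})$,
\begin{align}
|L_i-L_{i'}|&\leq N^\delta|i-i'|^{1/4}
&&\text{for all }i,i',\label{eq:hold}\\
\#\{i:L_i\leq\min L+\rho\}&\leq CN^{6\delta}\rho^4
&&\text{for all integers }\rho\geq1.\label{eq:count}
\end{align}
The first bound follows from the moment estimate with $b$ large. For the
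second, by monotonicity it suffices to prove the bound
$CN^{2\delta}\rho^4$ for $N^\delta\leq\rho\leq N$.

Consider the unconditioned contour process. The height is a simple random
walk, each upward step creates a vertex with a fresh label increment, and
the root has an infinite line of ancestors with label $0$. We recover the
uniform labeled tree by conditioning the walk to first hit $-1$ at time
$2N+1$, an event of probability at least $cN^{-3/2}$. Let
$m=\lceil\rho^2N^{-\delta}\rceil$. Call a time \emph{regular} if the $m$
nearest ancestors of the current vertex have labels within $\rho$ of the
current label. In the conditioned tree, by Hoeffding's inequality, all
times up to $2N$ are regular outside an event of probability at most
$CN^3e^{-N^\delta/4}$.

Fix an integer $\ell\in[-N,0]$. In the unconditioned process, start a
trial of duration $\rho^4$ at each regular time at which the label is at
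most $\ell+\rho$ and no trial is running. The trial succeeds if it ends
with a label below $\ell$. Given the past, with probability at least
$cm/\rho^2\geq cN^{-\delta}$, the walk drops by at most $m$ during the
trial and ends at least $\rho^2$ above its starting height. The final
label is then at most $\ell+2\rho$ plus a sum of at least $\rho^2$ fresh
increments. So each trial succeeds with conditional probability at least
$cN^{-\delta}$. The probability that the first $\lceil N^{2\delta}\rceil$
trials take place and fail is thus at most $e^{-cN^\delta}$. In the
conditioned tree, if $\min L=\ell$, every trial completed by time $2N$
fails. A union bound over $\ell$ and $\rho$ shows that the times counted
in \eqref{eq:count} are covered by $O(N^{2\delta})$ trials, outside an
event of probability $O(N^{-2})$. This proves the claim.

Assume \eqref{eq:hold} and \eqref{eq:count}. The ball of integer radius
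$\rho$ around $v_*$ meets at most $CN^{6\delta}\rho^4$ edges. Consider
points of this ball at mutual distances at least $r$, where $r\leq\rho$.
If $r<16N^\delta$, each edge carries at most $1+1/r$ of them, so there
are at most $CN^{10\delta}(\rho/r)^4$. If $r\geq16N^\delta$, associate
with each point a time $i$ whose corner emits an edge through it, and
then the set of times $i'$ with $|i'-i|\leq(r/(16N^\delta))^4$. For these
times, $c_{i'}$ is within distance $r/8+3<r/2$ of the point, and
$L_{i'}\leq\min L+2\rho$. The sets of times are therefore disjoint, and
\eqref{eq:count} gives the same bound.

Since $v_*$ is uniform given $Q_N$, these conclusions hold around all
vertices at once with probability $1-O(1/N)$. A ball of radius
$\rho\geq1$ is contained in a ball of integer radius at most $3\rho$
around a vertex. A ball of radius $\rho<1$ is a union of at most
$CN^{6\delta}$ segments of length at most $2\rho$. The lemma follows.
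\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quad}]
Fix $\eps\in(0,1)$, and let $G$ be $Q_N$ with all lengths divided by
$2N$. Take
\[
J=\lceil1/\eps\rceil+3,\qquad r_j=N^{-\eps j},\qquad K_j=N^{\eps^2}.
\]
Then \eqref{eq:scales} holds for large $N$, and $E_J\leq N^{6\eps}$. By
Lemma \ref{lmm:quad}, \eqref{eq:pack} holds with probability tending to
$1$. Two distinct vertices of $Q_N$ satisfy $r_j\leq d_0(x,y)\leq
r_{j-1}$ for some $j\in\{1,\dots,J-2\}$. Apply \eqref{eq:low} with index
$j+1$, and \eqref{eq:up} with index $j-1$, or the bound on $\diam f(V)$
if $j=1$. The ratio $|f(x)-f(y)|/d_0(x,y)$ lies between $N^{-O(\eps)}$
and $N^{O(\eps)}$, with absolute implicit constants. As $\eps$ is
arbitrary, this proves the first assertion.

An embedding in $\R^3$ with distortion $L$ gives, after scaling, $N+2$
points at mutual distances at least $1$ in a ball of radius $L\diam Q_N$.
So $L\diam Q_N\geq cN^{1/3}$. The second assertion follows, since
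$N^{-1/4}\diam Q_N$ is tight \cite{CS}.
\end{proof}

\section{Concluding remarks}

\paragraph{Other random surfaces.}
The proof of Theorem \ref{thm:bm} applies to any compact planar geodesic
space carrying a measure whose balls of radius $r$ have mass
$r^{Q+o(1)}$, uniformly in the center. It gives a quasi-Lipschitz
embedding in dimension $\max(4,\lceil Q\rceil)$, which is optimal when
$Q>3$. For Liouville quantum gravity, such volume estimates are proved on
compact subsets of the plane in \cite{AFS}.

\paragraph{Three dimensions.}
By \eqref{eq:vol}, a bounded map $f:S\to\R^3$ with $|f(x)-f(y)|\geq
cD(x,y)^s$ must have $s\geq4/3$. We do not know whether every $s>4/3$ is
attained by a Lipschitz map, nor whether the exponent $1/12$ in Theorem
\ref{thm:quad} is sharp. Our argument does not cover $n=3$ in Theorem
\ref{thm:main}, because it uses two coordinates to disconnect the fibers
and two more to separate them.

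\paragraph{The size of the loss.}
By \cite{Tr}, the embedding of Theorem \ref{thm:bm} cannot be made
bi-Lipschitz. Our construction loses a power of $K_j$ at each scale
$r_j$, and these losses accumulate. We leave open whether a power of
$\log(1/D(x,y))$ suffices in $\R^4$.

\end{document}
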